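\documentclass{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{Theorem}{Theorem}

\newcommand\bbB{\mathbb B}
\newcommand\bbC{\mathbb C}
\newcommand\bbF{\mathbb F}
\newcommand\bbR{\mathbb R}
\newcommand\cA{\mathcal A}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\fg{\mathfrak g}
\newcommand\fh{\mathfrak h}
\newcommand\fk{\mathfrak k}
\newcommand\fm{\mathfrak m}
\newcommand\IC{\operatorname{IC}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\SU{\operatorname{SU}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\pr{\operatorname{pr}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}
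\title[Hodge cohomology of QALE manifolds and quotients]
{The Hodge cohomology of QALE Calabi-Yau manifolds \\ and of hyperk\"ahler quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the space of $L^2$ harmonic forms on a QALE crepant resolution of $\bbC^n/\Gamma$, of any depth, is the image
of compactly supported cohomology in absolute cohomology. The same holds for every smooth K\"ahler or hyperk\"ahler quotient
of a vector space by a compact group. Both results follow from a scale invariant Poincar\'e inequality for differential forms on
large balls. We obtain it by comparing a complex of sheaves of $L^2$ forms at infinity with the complex given by the
decomposition theorem. No parametrix and no decay estimate for harmonic forms is needed.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

The \textbf{Hodge cohomology} of a complete Riemannian manifold $(M,g)$ is its space $L^2\cH^*(M)$ of square integrable
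harmonic forms. These forms are closed, and the natural map $H^p_c(M)\to H^p(M)$ factors through $L^2\cH^p(M)$, see
\cite{Anderson,SS}. Thus the Hodge cohomology is as small as the topology permits precisely when $\alpha\mapsto[\alpha]$
is an isomorphism
\begin{equation}\label{main}
L^2\cH^p(M)\cong \Im\{H^p_c(M)\to H^p(M)\}\qquad\text{for all } p.
\end{equation}
Vafa and Witten \cite{VW} predicted \eqref{main} for quiver varieties on the basis of S-duality, see also \cite{Hausel}.
It fails for the Taub-NUT metric, which carries an exact $L^2$ harmonic form.

Let $\Gamma\subset\SU(n)$ be finite and let $M$ be a crepant resolution of $\bbC^n/\Gamma$. If $\Gamma$ acts freely away from
the origin, the natural metrics on $M$ are asymptotically locally Euclidean, and their Hodge cohomology is well understood
\cite{Melrose,HHM}. Otherwise the singular strata reach infinity, and the natural metrics are the
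\textbf{quasi-asymptotically locally Euclidean} (QALE) metrics of Joyce \cite{Joyce}, who showed that each K\"ahler class of
such metrics contains a Ricci-flat one. The complexity of the geometry is measured by the depth, which is the length of the longest
chain of nested strata.

The Hodge cohomology of these manifolds has so far been computed only in special cases. Carron \cite{Carron} treated depth two,
which covers the subgroups of $\SU(3)$ and $\Sp(2)$. Kottke and Rochon \cite{KR} proved \eqref{main} for the Hilbert schemes of
points on $\bbC^2$, and extended Carron's results to many quasi-asymptotically conical (QAC) metrics of depth two. Their method rests
on a decay theorem for harmonic forms, proved with a pseudodifferential calculus. That theorem needs a spectral gap for the
operators induced on the strata. For quotients of spheres, the gap is verified in \cite{KR} when the relevant strata differ in complex
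dimension by at least two, a condition which already fails for diagonal subgroups of $\SU(4)$. Our first result settles the general case.

\begin{Theorem}\label{int.1}
Let $\Gamma\subset \SU(n)$ be any finite subgroup, $M$ a crepant resolution of $\bbC^n/\Gamma$, and $g$ a QALE K\"ahler metric on $M$,
for instance one of Joyce's Calabi-Yau metrics. Then \eqref{main} holds.
\end{Theorem}

When $\Gamma$ is abelian or symplectic, this gives an $L^2$ version of the McKay correspondence: the harmonic forms are counted by
the conjugacy classes which do not have $1$ as an eigenvalue, see Corollary~\ref{mckay}.

A second source of examples is the quotient construction. Hitchin \cite{Hitchin} showed that the Hodge cohomology of a hyperk\"ahler
quotient of a vector space lies in the middle degree, which leaves the problem of computing it there. Dimakis and Rochon \cite{DR} solved
this for quiver varieties whose parameters satisfy a genericity assumption, by showing that the metric is QAC and applying \cite{KR}.
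We allow any group, any representation and any smooth level.

\begin{Theorem}\label{int.2}
Let a compact Lie group $K$ act linearly on a Hermitian, respectively quaternionic Hermitian, vector space. Let $\zeta$ be a
$K$-invariant value of the moment map, respectively the hyperk\"ahler moment map, and suppose that $K$ acts freely on the level set of
$\zeta$. Then \eqref{main} holds for the K\"ahler, respectively hyperk\"ahler, quotient at $\zeta$.
\end{Theorem}

This includes the toric hyperk\"ahler manifolds of \cite{BD}. In the K\"ahler case Hitchin's theorem is not available, and harmonic
forms may occur in many degrees.

Both theorems come from one statement about a proper holomorphic map $\pi:M\to X$ onto a cone. We call a metric on $M$ adapted to $\pi$
if, near each ray of $X$, it is quasi-isometric to the product of a Euclidean space and an adapted metric of lower dimension,
see Definition~\ref{adapted}. Write $B_R\subset M$ for the preimage of the ball of radius $R$.

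\begin{Theorem}\label{int.3}
Every adapted metric satisfies \eqref{main}. Moreover, for large $R$, every exact $L^2$ form $\alpha$ on $B_{8R}$ has a primitive
$\beta$ on $B_R$ with $\|\beta\|\le CR\|\alpha\|$, where $C$ does not depend on $R$.
\end{Theorem}

This is the content of Theorems~\ref{poincare} and \ref{hodge} below. It does not cover metrics on smoothings of singular cones in general,
nor infinite dimensional quotients.

The plan of the proof is taken from Conlon, Mazzeo and Rochon \cite[\S3]{CMR}, who established a formula of the same shape as
\eqref{main} for the Dolbeault cohomology of asymptotically cylindrical K\"ahler manifolds. Building on \cite{Zucker,HHM}, they regard
weighted $L^2$ forms as a complex of fine sheaves on a compactification. A local $L^2$ Poincar\'e lemma identifies this complex with an object of
algebraic geometry, the sheaf of logarithmic forms, and an integration by parts then recovers the harmonic forms. We make two changes. Our
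algebraic object is $R\pi_*\bbC$ with its perverse filtration. Also, the pair of weights $\pm\epsilon$ used in \cite{CMR} is of use only if
harmonic forms are known to decay, so we replace it by a bound at each scale separately. The perverse filtration then records the growth of
cohomology classes, much as the Leray filtration does in the adiabatic limit of \cite{MM}. Logarithmic losses could arise at exactly the
weights where the spectral gap fails, and they are ruled out by the semisimplicity in the decomposition theorem.

We proceed as follows. Adapted metrics are defined in \S\ref{sec.def}, and the facts we need about perverse sheaves are collected in
\S\ref{sec.perv}. In \S\ref{sec.sheaf} we introduce the sheaves of $L^2$ forms and deduce estimates on large annuli. These are summed
in \S\ref{sec.ball}, where Theorem~\ref{int.3} is proved. Theorem~\ref{int.1} is derived in \S\ref{sec.qale} and Theorem~\ref{int.2} in
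\S\ref{sec.quot}.

\numberwithin{equation}{section}

\section{Metrics adapted to a conical morphism}\label{sec.def}

Cohomology has complex coefficients throughout. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of the scale $R$ and of the form or
class being estimated, and $a\asymp b$ if also $b\lesssim a$.

Given weights $a_1,\dots,a_N\ge1$, consider the dilations $\delta_t(z)=(t^{a_1}z_1,\dots,t^{a_N}z_N)$, $t>0$, of $\bbC^N$. Fix a
function $r$ on $\bbC^N$, smooth and positive away from $0$, with $r\circ\delta_t=tr$.

\begin{definition}
A \textbf{conical morphism} is a proper holomorphic map $\pi:M\to\bbC^N$ from a K\"ahler manifold of pure complex dimension $n$,
together with a lift of the dilations to an action on $M$ by biholomorphisms.
\end{definition}

We set $X=\pi(M)$ and $X^\times=X\setminus\{0\}$, and we write $r$ also for $r\circ\pi$. For $R>0$ and an interval $I\subset(0,\infty)$, let
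\[
B_R=\{r<R\}\subset M,\qquad A(I)=\{r\in I\}\subset M.
\]
The following definition is by induction on $n$. It is modelled on the local structure of the QAC metrics of \cite{DM,CDR}, but involves no
derivatives of the metric and does not require it to be K\"ahler.

\begin{definition}\label{adapted}
A Riemannian metric $g$ on $M$ is \textbf{adapted} to $\pi$ if for every $x\in X^\times$ there are:
\begin{itemize}
\item[(i)] an integer $b\ge1$ and a conical morphism $\pi_x$ with source $M_x$ of dimension $n-b$, image $X_x$, and an adapted metric $g_x$;
\item[(ii)] a biholomorphism $\psi$ from a dilation invariant neighborhood $U$ of $x$ in $X^\times$ onto an open subset of
$\bbC^b\times X_x$, which commutes with dilations (of weight one on $\bbC^b$) and sends $x$ to a point $(e,0)$;
\item[(iii)] for some $R_0$, a biholomorphism $\Psi$ covering $\psi$ from $\pi^{-1}(U\cap\{r>R_0\})$ onto the preimage of
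$\psi(U\cap\{r>R_0\})$ in $\bbC^b\times M_x$, such that $\Psi^*(g_{\bbC^b}+g_x)\asymp g$.
\end{itemize}
\end{definition}

If $M$ is compact, then $X^\times$ is empty and every metric is adapted.\begin{lemma}\label{lip}
If $g$ is adapted, then $|d\pi_i|_g\lesssim(1+r)^{a_i-1}$. In particular $|dr|_g$ is bounded on $\{r\ge1\}$ and $g$ is complete.
\end{lemma}
\begin{proof}
We use induction on $n$. Let $x\in X^\times$. Over the dilate by $\delta_R$ of a small neighborhood of $x$, we have
$\pi_i=R^{a_i}F_i(R^{-1}q,\delta_{1/R}\pi_x)$, where $q\in\bbC^b$ and $F_i$ is holomorphic near $(e,0)$. Since the weights of $\pi_x$ are at least
$1$, the inductive hypothesis shows that both arguments of $F_i$ have differential $O(R^{-1})$ there. Finitely many such neighborhoods cover
$X\cap\{r=1\}$, which gives the estimate. The bound on $dr$ follows by homogeneity, and $r$ is proper.
\end{proof}

\section{The perverse filtration}\label{sec.perv}

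We refer to \cite{dCM} for background. The intersection complex $\IC(S,L)$ of an irreducible analytic set $S$ is normalized to equal
$L[\dim S]$ on a dense open subset $S^\circ$, where $L$ is a local system. If $i:T\to S$ is any other stratum of a Whitney stratification
compatible with it, then
\begin{equation}\label{ic}
i^*\IC(S,L)\text{ lies in degrees}<-\dim T,\qquad i^!\IC(S,L)\text{ lies in degrees}>-\dim T.
\end{equation}
The decomposition theorem, due to \cite{BBD} for algebraic maps and to Saito \cite{Saito} for proper maps from K\"ahler manifolds, reads as follows.

\begin{theorem}
There is an isomorphism $\cF:=R\pi_*\bbC_M\cong\bigoplus_jP_j[-n-j]$, where each $P_j$ is a direct sum of intersection complexes.
\end{theorem}

We fix such an isomorphism. The \textbf{perverse filtration} $\cF_{\le k}=\bigoplus_{j\le k}P_j[-n-j]$ does not depend on this choice.
The cohomology sheaves of $\cF$, and hence of its summands, are locally constant along the orbits of the dilations. So the sums are finite,
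and restriction gives identifications
\[
H^p(M)=H^p(B_R)=\cH^p(\cF)_0,\qquad H^p_\infty:=H^p(A((0,\infty)))=H^p(A(I))
\]
for all $R$ and $I$. These spaces are finite dimensional and split into summands $H^p(M)_j$ and $H^p_{\infty,j}$. We call
$w=n+j-p$ the \textbf{weight} of such a summand. Choosing a norm on each summand, we put
\begin{equation}\label{norm}
|c|_R=\sum_jR^{\,n+j-p}|c_j|,\qquad R\ge1,
\end{equation}
for $c$ in either space. Up to uniform equivalence, $|\cdot|_R$ depends only on the perverse filtration.

\begin{lemma}\label{vertex}
The space $H^p(M)_j$ vanishes if $w<0$. The restriction $H^p(M)_j\to H^p_{\infty,j}$ is zero if $w=0$ and is an isomorphism if $w\ge1$.
In particular, $\Im\{H^p_c(M)\to H^p(M)\}$ is the summand of weight zero. It is the contribution of the intersection complexes supported at $0$.
\end{lemma}
\begin{proof}
Let $i$ be the inclusion of the origin. The restriction is the middle map in the exact sequence
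\[
H^{-w}(i^!P_j)\to H^{-w}(i^*P_j)\to H^{-w}(X^\times;P_j)\to H^{1-w}(i^!P_j).
\]
A summand of $P_j$ supported at $0$ contributes only to the first two terms, and only when $w=0$ (or to the last when $w=1$, where the
preceding term vanishes). For the other summands we apply \eqref{ic} with $T=\{0\}$. Finally, the image of $H^p_c(M)$ is the kernel of
$H^p(M)\to H^p_\infty$.
\end{proof}

Semisimplicity will be used through the following standard fact.

\begin{lemma}\label{hom}
Let $\cA$ be a bounded complex of sheaves on $X^\times$ such that each $\cH^l(\cA)$ is supported in an analytic set of dimension at most $-l$.
Let $P$ be a finite sum of intersection complexes and $E$ any vector space. If a morphism $\cA\to P\otimes E$ in the derived category
vanishes on cohomology sheaves, then it is zero.
\end{lemma}
\begin{proof}
We may take $P=\IC(S,L)$ and replace $\cA$ by its restriction to $S$. Choose a Whitney stratification compatible with $P$ and with the given analytic sets.
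On $S^\circ$ the complex $\cA$ lies in degrees $\le-\dim S$. So a morphism to $L[\dim S]\otimes E$ is determined by its effect on
$\cH^{-\dim S}$, and ours vanishes on $S^\circ$. Now add the remaining strata $i:T\to S$ in order of decreasing dimension. At each step, a
morphism which vanishes on the previous open set comes from $\Hom(i^*\cA,i^!P\otimes E)$. This group is zero by \eqref{ic}, since $i^*\cA$ lies in
degrees $\le-\dim T$.
\end{proof}

\section{Sheaves of $L^2$ forms at infinity}\label{sec.sheaf}

From now on $g$ is adapted, $\|\cdot\|$ is the $L^2$ norm of $g$ over the set where a form is defined, and $d$ is taken in the sense of distributions.
Our main estimate is the following.

\begin{theorem}\label{poincare}
For all sufficiently large $R$:
\begin{itemize}
\item[(a)] every $c\in H^p(M)$ is represented on $B_R$ by a closed form of norm $\lesssim|c|_R$;
\item[(b)] the class $c$ of a closed $L^2$ form $\alpha$ on $B_{8R}$ satisfies $|c|_R\lesssim\|\alpha\|$;
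\item[(c)] if $c=0$, then $\alpha=d\beta$ on $B_R$ with $\|\beta\|\lesssim R\|\alpha\|$.
\end{itemize}
\end{theorem}

For compact $M$ this is Hodge theory. The general case is proved by induction on $n$ in this section and the next, so we now assume it for all the models
$M_x$.

Consider the rescaled metrics $g_R=R^{-2}\delta_R^*g$. For a $p$-form $\alpha$,
\begin{equation}\label{scale}
\|\delta_R^*\alpha\|_{g_R}=R^{p-n}\|\alpha\|_g .
\end{equation}
Let $\bbF$ be the space of germs at $R=\infty$ of arbitrary complex functions of $R$, and $\bbB\subset\bbF$ the subspace of bounded germs.
To an open set $U\subset X^\times$, assign the germs at $R=\infty$ of families $(\alpha_R)$ of forms on $\pi^{-1}(U)$ with $\alpha_R$ and $d\alpha_R$
locally $L^2$. No regularity in $R$ is required. Let $\cG$ be the associated complex of sheaves. Let $\cL\subset\cG$ be the subcomplex
defined by requiring that
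\[
\|\alpha_R\|_{g_R}+\|d\alpha_R\|_{g_R}
\]
be bounded, as $R\to\infty$, over each compact subset of $U$.

By Lemma~\ref{lip}, if $f$ is smooth on $\bbC^N$, then $|d(f\circ\pi)|_{g_R}$ is bounded over compact subsets of $X^\times$, uniformly in $R$.
Hence $\cL$ and $\cG$ are complexes of fine sheaves. By a finite partition of unity, a section over a compact set is represented by a single family
defined over a neighborhood of that set.

Each $x$ has a basis of neighborhoods $U$ with $H^*(\pi^{-1}U)=\cH^*(\cF)_x$, and this space is finite dimensional. So the natural map
$\cF\otimes\bbF\to\cG$ is a quasi-isomorphism. We therefore get a morphism $\cL\to\cF\otimes\bbF$ in the derived category, which on
cohomology sends a closed family $(\alpha_R)$ to the germ of $R\mapsto[\alpha_R]$.

\begin{lemma}[Local Poincar\'e lemma]\label{local}
The map $\cH^p(\cL)\to\cH^p(\cF)\otimes\bbF$ is injective, with image
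\[
\bigoplus_j\cH^p(P_j[-n-j])\otimes R^{-j}\bbB .
\]
\end{lemma}
\begin{proof}
Fix $x\in X^\times$ and use the notation of Definition~\ref{adapted}. Let $Q_\epsilon\subset\bbC^b$ be the ball of radius $\epsilon$ about $e$, and
mark objects on $M_x$ with a superscript $x$. The sets $U_\epsilon=\psi^{-1}(Q_\epsilon\times\{r^x<\epsilon\})$ form a basis of neighborhoods of $x$.
For large $R$, the map $\Psi$ identifies $\pi^{-1}(\delta_RU_\epsilon)$ with $RQ_\epsilon\times B^x_{\epsilon R}$, with bi-Lipschitz constant
independent of $R$.

A class in $H^p(M_x)$ gives, through $\Psi$, a section of the local system $\cH^p(\cF)$ along the ray through $x$. The resulting isomorphism
$H^p(M_x)\cong\cH^p(\cF)_x$ is therefore the same for all $R$. It preserves the perverse filtrations, because $\Psi$ identifies $\cF$ with
\[
\bbC_{\bbC^b}\boxtimes\cF^x=\bigoplus_j\big(\bbC_{\bbC^b}[b]\boxtimes P^x_j\big)[-n-j].
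\]
Note also that $R^b|c|^x_R=\sum_jR^{n+j-p}|c_j|$.

Let $\alpha$ be a closed $L^2$ form on $RQ_{8\epsilon}\times B^x_{8\epsilon R}$. Apply the Poincar\'e homotopy in the first factor, averaged over
its center as in \cite[\S4]{IL}. This gives
\[
\alpha=\pr_2^*\bar\alpha+dT\alpha,\qquad \|T\alpha\|\lesssim R\|\alpha\|,\qquad R^b\|\bar\alpha\|\lesssim\|\alpha\|,
\]
where the closed form $\bar\alpha$ is an average of the restrictions of $\alpha$ to the slices $\{q\}\times B^x_{8\epsilon R}$. By
Theorem~\ref{poincare} for $M_x$, the class $c$ of $\alpha$ satisfies $R^b|c|^x_R\lesssim\|\alpha\|$. If $c=0$, then $\alpha$ has a primitive of norm
$\lesssim R\|\alpha\|$ on $RQ_\epsilon\times B^x_{\epsilon R}$. Conversely, every $c$ has a representative there of norm $\lesssim R^b|c|^x_R$,
pulled back from $M_x$. In view of \eqref{scale}, these three statements prove the lemma. The image does not depend on the splitting of the
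filtration, since $R^{-j}\bbB$ decreases with $j$.
\end{proof}

We now pass from stalks to annuli.

\begin{proposition}\label{annulus}
Let $I\subset I'\subset(0,\infty)$ be intervals, with $I$ compact of positive length and $I'$ open. For all sufficiently large $R$:
\begin{itemize}
\item[(a)] every $c\in H^p_\infty$ is represented on $A(RI)$ by a closed form of norm $\lesssim|c|_R$;
\item[(b)] the class $c$ of a closed $L^2$ form $\alpha$ on $A(RI')$ satisfies $|c|_R\lesssim\|\alpha\|$;
\item[(c)] if $c=0$, then $\alpha=d\beta$ on $A(RI)$ with $\|\beta\|\lesssim R\|\alpha\|$.
\end{itemize}
\end{proposition}
\begin{proof}
We first construct, by descending induction on $k$, morphisms $f_k:\cA_k\to\cF_{\le k}\otimes\bbF$ which on cohomology sheaves are injective with image
\begin{equation}\label{lattice}
\bigoplus_{j\le k}\cH^*(P_j[-n-j])\otimes R^{-j}\bbB .
\end{equation}
For large $k$ we take $\cA_k=\cL$, by Lemma~\ref{local}. Suppose that $f_k$ is given. By \eqref{lattice} and \eqref{ic}, the complex $\cA_k[n+k]$
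satisfies the support condition of Lemma~\ref{hom}. The morphism $\cA_k\to P_k[-n-k]\otimes(\bbF/R^{-k}\bbB)$ induced by $f_k$ vanishes on
cohomology sheaves, and hence vanishes. So the last component of $f_k$ lifts to a morphism $h_k$, which we complete to a morphism of
distinguished triangles
\[
\xymatrix{
\cA_{k-1}\ar[r]\ar[d]^{f_{k-1}}&\cA_k\ar[r]^-{h_k}\ar[d]^{f_k}&P_k[-n-k]\otimes R^{-k}\bbB\ar[d]\ar[r]^-{+1}&\\
\cF_{\le k-1}\otimes\bbF\ar[r]&\cF_{\le k}\otimes\bbF\ar[r]&P_k[-n-k]\otimes\bbF\ar[r]^-{0}&.
}
\]
Since $h_k$ is surjective on cohomology sheaves, $f_{k-1}$ has the required property. For $k\ll0$ the complex $\cA_k$ is acyclic.

Take hypercohomology over the compact set $Z_I=X\cap\{r\in I\}$. This commutes with tensoring by a vector space. Suppose that $f_{k-1}$ is injective on
hypercohomology. The connecting map of the lower triangle is zero, hence so is that of the upper one, and $f_k$ is injective as well. By ascending induction,
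\begin{equation}\label{inj}
H^p(Z_I;\cL)\longrightarrow H^p_\infty\otimes\bbF\quad\text{is injective.}
\end{equation}
The same induction describes the image $\Lambda(I)$ of this map. With $H_{\le k}=\bigoplus_{j\le k}H^p_{\infty,j}$,
\begin{equation}\label{graded}
\Lambda(I)\cap(H_{\le k}\otimes\bbF)\quad\text{projects onto}\quad H^p_{\infty,k}\otimes R^{-k}\bbB\qquad\text{for every }k.
\end{equation}

Part (c) follows from \eqref{inj}. Indeed, if it failed along a sequence $R_l\to\infty$, we could rescale the offending forms by \eqref{scale} to
have norm one, and put $\alpha_R=0$ for all other $R$. This would be a nonzero element of the kernel of \eqref{inj}. We use this way of
converting statements about germs into uniform estimates twice more below.

Let $N_{R,I}(c)$ be the infimum of the norms of the closed representatives of $c\in H^p_\infty$ on the interior of $A(RI)$. If $I_1\subset I_2$, then
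$\Lambda(I_2)\subset\Lambda(I_1)$, and \eqref{graded} forces equality. So $\Lambda=\Lambda(I)$ is independent of $I$. It follows that, for any $I$,
the space $\Lambda$ consists of the germs $c(R)$ for which $R^{p-n}N_{R,I}(c(R))$ is bounded. Hence the norms $N_{R,I}$ for different $I$ are uniformly
equivalent for large $R$. We write $N_R$ for one of them, and note that $N_{R'}\asymp N_R$ for $R\le R'\le2R$. By \eqref{graded}, the norm induced by
$N_R$ on $H_{\le k}/H_{\le k-1}$ is uniformly equivalent to $R^{n+k-p}|\cdot|$.

It remains to prove that $N_R\asymp|\cdot|_R$. Assume this on $H_{\le k-1}$, and let $c_k\in H^p_{\infty,k}$. Choose $s(R)\in H_{\le k-1}$ with
$N_R(c_k+s(R))\lesssim|c_k|_R$. Then $|s(2R)-s(R)|_R\lesssim|c_k|_R$, that is,
\[
|s(2R)_j-s(R)_j|\lesssim R^{k-j}|c_k|\qquad\text{for }j<k.
\]
The exponents are positive, so summing over dyadic scales gives $|s(R)|_R\lesssim|c_k|_R$. Thus $N_R(c_k)\lesssim|c_k|_R$, which is the upper bound on
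$H_{\le k}$. For the lower bound, let $c=c_k+c'$ with $c'\in H_{\le k-1}$. We have $|c_k|_R\lesssim N_R(c)$, and then
$|c'|_R\lesssim N_R(c')\le N_R(c)+N_R(c_k)\lesssim N_R(c)$. This proves (a) and (b).
\end{proof}

\section{Hodge theory for adapted metrics}\label{sec.ball}

Fix $\rho_0$ large enough for the finitely many pairs of intervals to which Proposition~\ref{annulus} is applied below. Put
\[
\rho_i=2^i\rho_0,\qquad O_0=B_{4\rho_0},\qquad O_i=A((\rho_i,4\rho_i))\quad\text{for } i\ge1.
\]

\begin{lemma}\label{glue}
Let $\xi_i$ be $L^2$ forms on $O_i$, $0\le i\le J$, such that $\xi_i-\xi_{i+1}$ is exact on $O_i\cap O_{i+1}$. Then there is a form $\xi$ on
$B_{4\rho_J}$ with $\xi=\xi_0$ on $B_{2\rho_0}$, $d\xi=d\xi_i$ on $O_i$, and $\|\xi\|^2\lesssim\sum_i\|\xi_i\|^2$, uniformly in $J$.
\end{lemma}
\begin{proof}
By Proposition~\ref{annulus}(c), on $A([\frac52\rho_i,\frac72\rho_i])$ we have $\xi_i-\xi_{i+1}=d\gamma_i$ with
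$\|\gamma_i\|\lesssim\rho_i(\|\xi_i\|+\|\xi_{i+1}\|)$. Let $\chi_i$ be a function of $r$ which equals $0$ near the inner end of this annulus and $1$ near the
outer end, with $|d\chi_i|\lesssim\rho_i^{-1}$. Set $\xi=\xi_i-d(\chi_i\gamma_i)$ on the annulus, and $\xi=\xi_i$ between it and the preceding one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{poincare}]
Choose $J$ with $\rho_J\le R<2\rho_J$. Split $H^*_\infty=H_+\oplus H_-$ into the summands of weight $w\ge1$ and $w\le0$. By Lemma~\ref{vertex},
$H_+$ is the image of $H^*(M)$, and the kernel of restriction has weight zero.

For (a), let $\xi_0$ represent $c$ on $O_0$ with norm $\lesssim|c|_1$. For $i\ge1$, let $\xi_i$ represent its restriction $c_+\in H_+$ on $O_i$ with
norm $\lesssim|c_+|_{\rho_i}$. These bounds grow geometrically in $i$, so Lemma~\ref{glue} gives a closed form of norm $\lesssim|c|_R$. Its class is $c$, because
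it equals $\xi_0$ on $B_{2\rho_0}$.

For (b), the components of $c$ of positive weight are bounded by Proposition~\ref{annulus}(b). The component of weight zero is bounded by the norm of $\alpha$
on the fixed set $O_0$.

For (c), let $a_i$ be the norm of $\alpha$ on $A((\rho_i/2,8\rho_i))$, or on $B_{8\rho_0}$ if $i=0$. Thus $\sum a_i^2\lesssim\|\alpha\|^2$. There are
primitives $\beta_i$ of $\alpha$ on $O_i$ with $\|\beta_i\|\lesssim\rho_ia_i$. For $i\ge1$ this is Proposition~\ref{annulus}(c), and for $i=0$ it is Hodge
theory on a fixed compact manifold with boundary. The class $e_i\in H^{p-1}_\infty$ of $\beta_i-\beta_{i+1}$ satisfies
$|e_i|_{\rho_i}\lesssim\rho_i(a_i+a_{i+1})$. Write $e_i=e_i^++e_i^-$ with $e_i^\pm\in H_\pm$, and define
\[
c_i=\sum_{i\le l<J}e_l^+-\sum_{0\le l<i}e_l^-,\qquad 0\le i\le J .
\]
Then $c_i-c_{i+1}=e_i$ and $c_0\in H_+$. By \eqref{norm}, we have $|e_l^+|_{\rho_i}\le(\rho_i/\rho_l)|e_l|_{\rho_l}$ for $l\ge i$, and
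$|e_l^-|_{\rho_i}\le|e_l|_{\rho_l}$ for $l<i$. The Cauchy-Schwarz inequality gives
\[
|c_i|_{\rho_i}\lesssim\rho_i\,(J-i+1)^{1/2}\|\alpha\| .
\]
Let $\eta_i$ be a closed form on $O_i$ which represents $c_i$ and has norm $\lesssim|c_i|_{\rho_i}$. For $i=0$ this is possible because $c_0$ extends to $M$.
The primitives $\beta_i-\eta_i$ now have exact differences, and Lemma~\ref{glue} assembles them into a primitive $\beta$ with
\[
\|\beta\|^2\lesssim\sum_{i\le J}\rho_i^2\,(J-i+1)\|\alpha\|^2\lesssim R^2\|\alpha\|^2 .
\]
This completes the induction.
\end{proof}

\begin{theorem}\label{hodge}
If $g$ is adapted, then $\alpha\mapsto[\alpha]$ is an isomorphism from $L^2\cH^p(M)$ onto $\Im\{H^p_c(M)\to H^p(M)\}$.
\end{theorem}
\begin{proof}
Since $g$ is complete, each $\alpha\in L^2\cH^p(M)$ is closed and coclosed. By Theorem~\ref{poincare}(b), $|[\alpha]|_R$ stays bounded as
$R\to\infty$. So $[\alpha]$ has weight zero, and it lies in the image of $H^p_c(M)$ by Lemma~\ref{vertex}.

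Suppose that $[\alpha]=0$. We use the cutoff argument of \cite{Hitchin}. Write $\alpha=d\beta$ on $B_R$ with $\|\beta\|\lesssim R\|\alpha\|$. Let
$\chi\ge0$ be supported in $B_R$ and equal to $1$ on $B_{R/2}$, with $|d\chi|\lesssim R^{-1}$. As $d^*\alpha=0$,
\[
\int\chi|\alpha|^2=-\langle d\chi\wedge\beta,\alpha\rangle\lesssim\|\alpha\|\,\|\alpha\|_{L^2(\{r\ge R/2\})}.
\]
The right side tends to $0$ as $R\to\infty$, so $\alpha=0$.

Surjectivity is the observation of \cite{Anderson,SS}. A closed form with compact support differs from its harmonic projection by an $L^2$ limit of
exact forms. Such a limit pairs to zero with every compactly supported closed form, so it is exact by Poincar\'e duality.
\end{proof}

\section{QALE manifolds}\label{sec.qale}

Let $\pi:M\to\bbC^n/\Gamma$ be a crepant resolution, and embed $\bbC^n/\Gamma$ in $\bbC^N$ by homogeneous invariant polynomials. For
$x\in\bbC^n\setminus\{0\}$, let $\Gamma_x$ be its stabilizer, $V_x$ the fixed space of $\Gamma_x$, and $W_x=V_x^\perp$. Let $\nu$ be the distance
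to the union of those fixed spaces of subgroups of $\Gamma$ which do not contain $V_x$.

We use the following facts from \cite[\S\S9.1--9.3]{Joyce}. There is a crepant resolution $Y_x$ of $W_x/\Gamma_x$ such that, where $\nu$ is large, the natural map
$V_x\times W_x/\Gamma_x\to\bbC^n/\Gamma$ lifts to a local biholomorphism from $V_x\times Y_x$ to $M$. If $g$ is a QALE K\"ahler metric, then there is a QALE
K\"ahler metric $g_x$ on $Y_x$ such that the pullback of $g$ differs from $g_{V_x}+g_x$ by $O(\nu^{-2})$.

\begin{proof}[Proof of Theorem~\ref{int.1}]
Let $\Omega=dz_1\wedge\dots\wedge dz_n$, which lifts to a nowhere vanishing form on $M$. If $E$ is a $\Gamma$-invariant linear vector field, then
$\iota_E\Omega$ is an invariant holomorphic form, so it extends holomorphically to $M$ by \cite[Lemma~1.11]{Steenbrink}. Hence $E$ lifts to $M$, and the lift
is complete because $\pi$ is proper. Taking for $E$ the Euler field shows that $\pi$ is a conical morphism.

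On a small conic neighborhood of $x$, the map $V_x\times W_x/\Gamma_x\to\bbC^n/\Gamma$ is injective and $\nu\asymp r$. The facts recalled above thus give the charts
of Definition~\ref{adapted}, with $\bbC^b=V_x$ and $M_x=Y_x$. By induction on $n$, the metric $g$ is adapted, and Theorem~\ref{hodge} applies.
\end{proof}

If $\gamma\in\Gamma$ has eigenvalues $e^{2\pi i\theta_l}$ with $0\le\theta_l<1$, its \textbf{age} is $\sum\theta_l$. By Batyrev's theorem \cite{Batyrev}, a projective crepant resolution
has no odd cohomology, and $\dim H^{2k}(M)$ is the number of conjugacy classes of age $k$.

\begin{corollary}\label{mckay}
In Theorem~\ref{int.1}, suppose that $\pi$ is projective and that $\Gamma$ is abelian or contained in $\Sp(n/2)$. Then $\dim L^2\cH^p(M)$ is the
number of conjugacy classes of age $p/2$ which do not have $1$ as an eigenvalue.
\end{corollary}
\begin{proof}
In the symplectic case $\pi$ is semismall \cite{Kaledin}, so $P_j=0$ for $j\ne0$, and the summand of weight zero is $H^n(M)$. The age of $\gamma$ is half the codimension of its fixed
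space, and the claim follows.

In the abelian case we may take $\Gamma$ diagonal. The torus $(\bbC^*)^n/\Gamma$ acts on $M$, as we saw above, and $\pi$ is trivial over each orbit. So every simple
summand of $\cF$ is the intersection complex, with constant coefficients, of an orbit closure $\bbC^S/\Gamma$, where $S\subset\{1,\dots,n\}$. These closures are
rational homology manifolds, so the summands are shifted constant sheaves. Let $m_S(t)$ be the generating polynomial of the degrees of those supported on $\bbC^S/\Gamma$.
Batyrev's theorem for the resolutions $Y_x$ computes the stalks of $\cF$, and gives
\[
\sum_{S'\supset S}m_{S'}(t)=\sum_{\gamma|_{\bbC^S}=1}t^{2\operatorname{age}(\gamma)}\qquad\text{for all }S.
\]
By inclusion and exclusion, $m_\emptyset(t)$ is the sum over those $\gamma$ which fix no coordinate. Now apply Lemma~\ref{vertex}.
\end{proof}

\section{K\"ahler and hyperk\"ahler quotients}\label{sec.quot}

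To show that quotient metrics are adapted, we must move points between level sets by bounded elements of the complexified group, even close to points with
large stabilizer. The next lemma makes this possible. We write $\xi u$ for the infinitesimal action of $\xi\in\fk$ at $u$.

\begin{lemma}\label{bounded}
Let a compact Lie group $K$ act on a manifold $O$. Let $\lambda$ be a smooth invariant $1$-form, and $\Theta$ a smooth invariant field of bilinear forms
with $\Theta(w,w)>0$ for $w\ne0$. At points $u$ with finite stabilizer, define $\eta(u)\in\fk$ by
\[
\Theta(\eta u,\xi u)=\lambda(\xi u)\qquad\text{for all }\xi\in\fk .
\]
Then every point of $O$ has a neighborhood on which $\eta$ is bounded.
\end{lemma}
\begin{proof}
By induction we may assume the lemma for all proper closed subgroups of $K$. Let $u_0\in O$ have stabilizer $H$, and split $\fk=\fh\oplus\fm$ in an $H$-invariant way.

Suppose first that $H\ne K$. By equivariance it suffices to bound $\eta$ on a slice $S$ through $u_0$. Along $S$ we have $TO=TS\oplus\fm u$. For $w\in TS$, let
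$\widehat w\in w+\fm u$ be determined by $\Theta(\widehat w,\fm u)=0$. Let $\ell\in\fm u$ be determined by $\Theta(\ell,\cdot)=\lambda$ on $\fm u$. If $\eta'$ is the
$\fh$-component of $\eta$, then $\eta u=\widehat{\eta'u}+\ell$. So $\eta'$ solves the problem for $H$ acting on $S$, with the smooth invariant data
\[
\Theta'(w,w')=\Theta(\widehat w,w'),\qquad\lambda'=\lambda-\Theta(\ell,\cdot).
\]
Since $\Theta'(w,w)=\Theta(\widehat w,\widehat w)>0$, the element $\eta'$ is bounded near $u_0$. Hence so is $\eta$.

If $H=K$, linearize the action as $N_0\oplus N_1$, where $N_0$ is the fixed space. By invariance, $\lambda|_{N_1}$ vanishes at the points of $N_0$. Write $u=n_0+sw$, with $w$
in the unit sphere $\Sigma$ of $N_1$. The restrictions to $T_w\Sigma$ of $\Theta_{n_0+sw}$ and $s^{-1}\lambda_{n_0+sw}$ define the same $\eta$, and they are smooth across
$s=0$. Extend them to $N_0\times\bbR\times\Sigma$, near $\{(0,0)\}\times\Sigma$, by the Euclidean metric and by zero on the first two factors. No point of this manifold is fixed by $K$, so the first case and
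the compactness of $\Sigma$ finish the proof.
\end{proof}

Now let $K$ act unitarily on $V$, and put $G=K^{\bbC}$. Let $\lambda$ be the Liouville form $\lambda_u=\frac12\langle iu,\cdot\rangle$. The moment map is
$\mu(u)(\xi)=\lambda(\xi u)$, and it satisfies $d\mu(i\eta u)(\xi)=-\langle\eta u,\xi u\rangle$. In the K\"ahler case set $W=V$. In the quaternionic case, let
$J$ be a second complex structure, $\omega_\bbC$ the holomorphic symplectic form, $\mu_\bbC$ its moment map, and $W=\mu_\bbC^{-1}(0)$. For the moment we consider only
the level sets
\[
Z(\zeta)=W\cap\mu^{-1}(\zeta),\qquad \zeta\in(\fk^*)^K,
\]
and we assume that $Z=Z(\zeta)$ is nonempty with free $K$-action.

We recall the basic facts of Kempf-Ness theory \cite{King,HL}. A $G$-orbit meets $Z$ in at most one $K$-orbit, $G$ acts freely on the open subset $GZ$ of $W$, and
$M=Z/K=GZ/G$ is K\"ahler. The length of a tangent vector at $u\in Z$ is its quotient norm in $T_uW/\fg u$. Homogeneous generators of $\bbC[V]^G$ define a map $\pi$ on $V$, each
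nonempty fibre of which meets $\mu^{-1}(0)$ in exactly one $K$-orbit. By homogeneity this implies
\begin{equation}\label{proper}
|u|^2\lesssim|\mu(u)|+r(\pi(u))^2 .
\end{equation}
In particular $\pi$ induces a proper map on $M$.

Apply Lemma~\ref{bounded} to $\lambda$ and the Euclidean metric. The resulting $\eta$ is homogeneous of degree zero, and hence bounded. The flow $\dot u=-i\eta u$ multiplies
$\mu$ by $e^\tau$ in time $\tau$. Points with finite stabilizer in $G$ are dense in $V$, so by taking limits we obtain:
\begin{equation}\label{dilate}
\text{for each $\tau$ there is a compact $C\subset G$ such that every $u\in V$ has $\mu(gu)=e^\tau\mu(u)$ for some $g\in C$.}
\end{equation}
Thus $GZ$ is invariant under dilations, and $\pi:M\to\bbC^N$ is a conical morphism.

\begin{proposition}\label{quot}
The quotient metric on $M$ is adapted to $\pi$. Moreover, $|\xi u|\ge c|\xi|$ for all $u\in Z$ and $\xi\in\fg$, with a constant $c>0$.
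\end{proposition}
\begin{proof}
We argue by induction on $\dim V$. Let $x\in X^\times$, and let $v\in Z(0)$ lie over $x$. Let $H\subset K$ be its stabilizer, and write $\fk=\fh\oplus\fm$. Put $N'=0$ in the
K\"ahler case and $N'=J\fg v$ in the quaternionic case, and let $N$ be the orthogonal complement of $\fg v\oplus N'$. Since all moment maps vanish at $v$, we have
$v\in N$. Decompose $N=N^H\oplus N_1$, so that $b=\dim_\bbC N^H\ge1$. Let $W_N$ and $Z_N(\cdot)$ denote the analogues of $W$ and $Z(\cdot)$ for $H$ acting on $N$. Our
model $M_x$ will be the quotient of $N_1$ by $H$ at the level $\zeta|_\fh$.

\emph{The holomorphic chart.} In the quaternionic case, $N'$ is isotropic and $\omega_\bbC$-orthogonal to $N$. Hence $\mu_\bbC(n+y)|_\fh=\mu_\bbC(n)|_\fh$ for $n\in N$ and $y\in N'$.
By the implicit function theorem, the equation $\mu_\bbC(n+y)|_\fm=0$ determines $y=y(n)$ near $v$. This map is holomorphic, equivariant and homogeneous of degree one, and it
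vanishes to second order at $v$. In the K\"ahler case put $y=0$. We use Luna's slice theorem \cite{Luna} in its analytic form \cite{Snow}; see \cite{Mayrand} for the local models of
hyperk\"ahler quotients. It shows that $y$ extends to a neighborhood of $v$ which is saturated for the quotient by $H^\bbC$, and that
\begin{equation}\label{luna}
G\times_{H^\bbC}W_N\longrightarrow W,\qquad[g,n]\longmapsto g(n+y(n)),
\end{equation}
is a biholomorphism between saturated neighborhoods of the orbit of $v$. It commutes with dilations, so it extends to conic neighborhoods. On the affine quotients it induces the inverse
of the required map $\psi$.

\emph{Comparison of level sets.} Rescale by $R^{-1}$, so that the level becomes $\sigma=R^{-2}\zeta$. By \eqref{proper}, points of $Z(\sigma)$ over a small neighborhood of $x$ are
close to $Kv$ when $R$ is large. Likewise the corresponding points of $Z_N(\sigma|_\fh)$ are close to $v$. For $n\in N$ near $v$ and $\sigma$ small, there is a unique small
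$\theta\in\fm$ such that
\[
u(n)=e^{i\theta}(n+y(n))\quad\text{satisfies}\quad\mu(u(n))|_\fm=\sigma|_\fm .
\]
The map $u$ is $H$-equivariant and smooth in $(n,\sigma)$, and its differential at $(v,0)$ is the inclusion of $N$. Every point of $Z(\sigma)$ near $Kv$ has the form $k\,u(n)$ with
$k\in K$ and $n\in W_N$ near $v$. Such points exist because $x\in\pi(M)$. The corresponding $n$ have trivial stabilizer in $H^\bbC$, so points with finite stabilizer are dense in $N$.

We now use Moser's method. Put $\lambda_0=\lambda|_N$, $\lambda_1=u^*\lambda$ and $\lambda_t=(1-t)\lambda_0+t\lambda_1$. For $\xi\in\fh$ we have $\lambda_0(\xi n)=\mu(n)(\xi)$ and
$\lambda_1(\xi n)=\mu(u(n))(\xi)$. Near $v$, the form $\Theta_t(w,w')=d\lambda_t(w',iw)$ is close to the Euclidean metric. Starting from a point with finite stabilizer in $H^\bbC$, solve
\[
\dot n=i\eta n,\qquad\text{where}\quad\Theta_t(\eta n,\xi n)=(\lambda_1-\lambda_0)(\xi n)\quad\text{for all }\xi\in\fh .
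\]
Then $\lambda_t(\xi n_t)$ is independent of $t$. By Lemma~\ref{bounded}, with $t$ and $\sigma$ included as extra variables, $\eta$ is uniformly bounded near $v$. The flow fixes the component in
$N^H$ and changes the size of the component in $N_1$ by a bounded factor. So it exists on $[0,1]$, in either direction, if it starts close enough to $v$.

By density, we obtain a compact set $C\subset H^\bbC$ with the following property. For every $n$ near $v$ and every small $\sigma$, there are $h,h'\in C$ with
\[
\mu(u(hn))|_\fh=\mu(n)|_\fh,\qquad\mu(h'n)|_\fh=\mu(u(n))|_\fh .
\]
Thus, over a neighborhood of $x$, the map \eqref{luna} matches the $H^\bbC$-orbits which meet $Z_N(\sigma|_\fh)$ with the $G$-orbits which meet $Z(\sigma)$. Moreover, if
$n\in Z_N(\sigma|_\fh)$, then $g(n+y(n))\in Z(\sigma)$ for some $g$ in a fixed compact subset of $G$.

Any point $n_1$ of the level set of $\zeta|_\fh$ in $N_1$ gives such a point $n=v+R^{-1}n_1$ for large $R$. So $H$ acts freely on that level set, and $M_x$ is a smooth quotient, to which the
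inductive hypothesis applies. The matching of orbits is the biholomorphism $\Psi$, with values in $N^H\times M_x$.

\emph{Comparison of metrics.} Elements of a compact subset of $G$ change quotient norms by a bounded factor. So we may compute lengths in $M$ at $u_0=n+y(n)$. Near $v$, the splitting
$V=\fm^\bbC u_0\oplus(N\oplus N')$ is uniformly transverse, and $dy$ is bounded. Hence the quotient norms on $T_{u_0}W/\fg u_0$ and $T_nW_N/\fh^\bbC n$ are uniformly equivalent. The latter is the product
metric on $N^H\times M_x$. Therefore $g$ is adapted.

The same splitting gives $|\xi u_0|\gtrsim|\xi_\fm|+|\xi_\fh n|$. Undoing the rescaling and using the inductive hypothesis, we get $|\xi u|\gtrsim|\xi|$ over a conic neighborhood of $x$ for large
$r$. Finitely many such neighborhoods cover all but a compact part of $Z$, on which $G$ acts freely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{int.2}]
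Proposition~\ref{quot} and Theorem~\ref{hodge} prove the K\"ahler case, and the hyperk\"ahler case when $\zeta=(\zeta_1,0,0)$. Since $L^2\cH^*$ is the reduced $L^2$ cohomology, \eqref{main} is invariant under
bi-Lipschitz diffeomorphisms. We use this to treat a general level $\zeta=(\zeta_1,\zeta_2,\zeta_3)$.

There are finitely many conjugacy classes of stabilizers in $V$. After a generic rotation of the complex structures $I_1,I_2,I_3$, we may therefore assume that any stabilizer subalgebra
annihilated by $\zeta_1$ is also annihilated by $\zeta_2$ and $\zeta_3$. Let $Z_t$ be the level set of $(\zeta_1,t\zeta_2,t\zeta_3)$. For $t>0$, multiply by $t^{1/2}$ and apply \eqref{dilate}.
This matches the $G$-orbits meeting $Z_1$ with those meeting $Z_t$, by bounded elements of $G$. So $K$ acts freely on $Z_t$, and $Z_t/K$ is bi-Lipschitz to $Z_1/K$.

Next, $K$ acts freely on $Z_0$. Let $u\in Z_0$ have stabilizer $S$, with Lie algebra $\mathfrak s$. Then $\zeta_1$ annihilates $\mathfrak s$, and hence so do $\zeta_2$ and $\zeta_3$. Since the level is invariant, the spaces
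$I_a\fk u$ are mutually orthogonal. So the differential of the hyperk\"ahler moment map at $u$ is onto $\mathfrak s^0\otimes\bbR^3$, where $\mathfrak s^0$ is the annihilator of $\mathfrak s$. Taking $S$-invariants, the moment map restricts to a map
$V^S\to(\mathfrak s^0)^S\otimes\bbR^3$ which is a submersion at $u$. Hence $V^S$ meets $Z_t$ for small $t>0$, and $S$ is trivial.

By Proposition~\ref{quot}, we have $|\xi u|\ge c|\xi|$ on $Z_0$. Define $\eta_a\in\fk$ by $\langle\eta_au,\xi u\rangle=-\zeta_a(\xi)$, and let $Y=I_2\eta_2u+I_3\eta_3u$. This invariant vector field is tangent to
$\bigcup_tZ_t$ and increases $t$ at unit speed. On the set where $|\xi u|\ge\frac c2|\xi|$ for all $\xi\in\fk$, both $Y$ and its derivative are bounded, because $\xi u$ is linear in $u$. So for small $t_0$, the flow of $Y$ maps
$Z_0\times[0,t_0]$ onto an open and closed subset of $\bigcup_{0\le t\le t_0}Z_t$, and it is bi-Lipschitz on each level.

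This subset is the whole union. Indeed, the rescaling above joins any point of $Z_t$, $t>0$, to a path $u_s\in Z_s$, $0<s\le t$, along which $\pi(u_s)\to0$ as $s\to0$. By \eqref{proper}, the path accumulates at a point of $Z_0$.
Thus $Z_0$ is nonempty, and $Z_0/K$ is bi-Lipschitz to $Z_{t_0}/K$, and hence to $Z_1/K$.
\end{proof}

\end{document}
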